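\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HM}{\mathrm{HM}}
\newcommand{\ZC}{Z^{\mathrm{3C}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\be}{\bar\eta}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Dt}{\widetilde{D}}
\newcommand{\mt}{\widetilde{m}}
\newcommand{\Prob}{\mathbb{P}}
\title[Elliptic SOS and three-colour models with DWBC]{Asymptotics of the elliptic solid-on-solid and three-colour models with domain-wall boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Baxter's elliptic solid-on-solid model is considered on an $n\times n$ grid with domain-wall boundary conditions, so that its configurations are alternating sign matrices. An explicit asymptotic formula for the partition function, with exponentially small relative error, is obtained for all real crossing and dynamical parameters, and for inhomogeneous spectral parameters in the regime of positive weights. A special case gives the asymptotics of the three-colour model in algebraic form, and proves Rosengren's conjecture for its free energy. Limit theorems for the numbers of squares of each colour follow. The proof compares the elliptic Izergin--Korepin determinant with a second determinant, for which the quadratic relation supplied by the Desnanot--Jacobi identity can be solved.
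\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}\label{intro}
Much of what is known about large alternating sign matrices (ASMs) has been extracted from one formula, that of Izergin~\cite{Ize87} and Korepin~\cite{Kor82} for the partition function of the six-vertex model with domain-wall boundary conditions (DWBC).

Results of this kind include the following: a proof of the product formula for the number of ASMs (Kuperberg~\cite{Kup96}, after a different proof by Zeilberger~\cite{Zei96}); the free energy of the model (Korepin and Zinn-Justin~\cite{KorZin00}, and Zinn-Justin~\cite{Zin00}); asymptotic formulae for its partition function (Bleher and Fokin~\cite{BleFok06}, and Bleher and Liechty~\cite{BleLie10}); and limit laws near its boundary (Gorin and Liechty~\cite{GorLie23}). For recent work on its limit shape, see Bufetov~\cite{Buf26}.

The six-vertex model is a limiting case of the elliptic solid-on-solid (SOS) model of Baxter~\cite{Bax73}. With DWBC the two models have the same configurations, but the SOS weights depend on the heights of an ASM as well as on their differences. One special case is the three-colour model of Baxter~\cite{Bax70}, in which each height is weighted according to its residue modulo~$3$. The SOS partition function is known for finite~$n$, but as a signed sum of determinants, and it seems that not even its free energy has previously been determined. For the three-colour model, a formula for the free energy was conjectured by Rosengren~\cite{Ros11}.

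The main result of this paper, Theorem~\ref{thm}, gives the SOS partition function with DWBC up to a factor $1+O(e^{-cn})$. The crossing and dynamical parameters are arbitrary, and every row and column may carry its own spectral parameter. Among the consequences are the corresponding formula for the three-colour model, with an explicit algebraic constant (Corollary~\ref{cor3C}), and Rosengren's conjecture (Corollary~\ref{corRos}). The models are defined in Section~\ref{defprop}, earlier work is reviewed in Section~\ref{prev}, and the new results are stated in Section~\ref{newres} and proved in Section~\ref{proof}.

Part of the approach resembles a device of Behrend~\cite{Beh13}, who applied the Desnanot--Jacobi identity to the Izergin--Korepin matrix while keeping the spectral parameters of its outer rows and columns free. This gives a quadratic relation among determinants of three consecutive sizes. Here, the Fourier coefficients of the matrix entries are multiplied by factors which tend rapidly to~$1$. The analogous quadratic relation can then be solved, and its solution is a classical determinant of Frobenius~\cite{Fro82}.

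The key step is to show that this alteration changes the determinant only by an explicit factor, up to an exponentially small error. Both determinants are sums over $n$-element sets of half-integers. In the altered one, a Fourier coefficient with respect to one free row parameter and one free column parameter gives the probability that a given half-integer is missing from the set. This probability is exponentially small for all the half-integers at which the alteration matters. The signed sum of determinants then becomes a theta series, which can be rearranged into a series of positive terms.

Several ingredients have antecedents. The expansion over sets of integers, and the presence of a fully occupied region, appear in the work of Zinn-Justin~\cite{Zin00} on the antiferroelectric six-vertex model. An Izergin--Korepin determinant was replaced by a Cauchy determinant, heuristically and in another context, by Kitanine, Maillet, Slavnov and Terras~\cite{KitMaiSlaTer02}. The Frobenius determinant was used to obtain correlation functions of a point process by Borodin~\cite{Bor07}.

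\section{Definitions and basic properties}\label{defprop}
\subsection{Height matrices and three-colourings}
Let $\HM(n)$ be the set of integer matrices $(h_{ij})_{0\le i,j\le n}$ in which adjacent entries differ by~$1$, and
\[h_{0j}=j,\qquad h_{i0}=i,\qquad h_{nj}=n-j,\qquad h_{in}=n-i.\]
The rule $A_{ij}=\frac12(h_{i-1,j}+h_{i,j-1}-h_{i-1,j-1}-h_{ij})$ is a bijection from $\HM(n)$ to the set of $n\times n$ ASMs. Reduction modulo~$3$ is a bijection from $\HM(n)$ to the set of proper three-colourings of an $(n+1)\times(n+1)$ board with the corresponding boundary colours.

For positive weights $t_0$, $t_1$ and $t_2$, whose subscripts will always be read modulo~$3$, the three-colour partition function is
\begin{equation}\label{Z3C}
\ZC_n(t_0,t_1,t_2)=\sum_{h\in\HM(n)}\;\prod_{i,j=0}^n t_{h_{ij}}.
\end{equation}
For example, $\ZC_1=t_0^2t_1^2$ and $\ZC_2=t_0^2t_1^4t_2^2(t_0+t_2)$. Define $T\ge27$, $\zeta\in(0,1]$ and $W$ by
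\begin{equation}\label{TW}
T=\frac{(t_0t_1+t_0t_2+t_1t_2)^3}{(t_0t_1t_2)^2}=\frac{2(\zeta^2+4\zeta+1)^3}{\zeta(\zeta+1)^4},\qquad
W=\frac{(\zeta+2)^{3/4}(2\zeta+1)^{3/4}}{2^{2/3}\,\zeta^{1/12}(\zeta+1)^{4/3}}.
\end{equation}
In terms of $\sigma=\zeta+1/\zeta\ge2$,
\begin{equation}\label{sigma}
T=\frac{2(\sigma+4)^3}{(\sigma+2)^2},\qquad W=\frac{(2\sigma+5)^{3/4}}{(2\sigma+4)^{2/3}}.
\end{equation}
The first of these is increasing in~$\sigma$, so $\zeta$ is uniquely determined, and $\zeta=1$ if and only if $t_0=t_1=t_2$.

\subsection{Theta functions}
Let $\K=\Z+\frac12$, and for $\omega>0$ define
\begin{align*}
d_\omega&=e^{-\omega/24}\prod_{m\ge1}(1-e^{-m\omega}),&
[w]_\omega&=d_\omega^{-3}\sum_{m\in\K}(-1)^{m-1/2}e^{-(w-m\omega)^2/2\omega},\\
\Theta_\omega(z)&=\sum_{m\in\Z}z^m e^{-m^2\omega/2},&
\{w\}_\omega&=\sum_{m\in\K}e^{-(w-m\omega)^2/2\omega}.
\end{align*}
Up to constant factors, $[w]_\omega$ and $\{w\}_\omega$ are the Jacobi functions $\vartheta_1(\pi w/\omega)$ and $\vartheta_4(\pi w/\omega)$ with nome $e^{-2\pi^2/\omega}$. The following facts are classical~\cite{Wei76,WhiWat27}.

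The function $[w]_\omega$ is odd and $\omega$-antiperiodic, has derivative~$1$ at~$0$, and has simple zeros on $\omega\Z+2\pi\ii\Z$. The function $\{w\}_\omega$ is even and $\omega$-periodic, and is positive for real~$w$. Both are multiplied by $-e^{(2\pi^2-2\pi\ii w)/\omega}$ when $w$ is increased by $2\pi\ii$. Also,
\begin{gather}
\label{shift}[w+\pi\ii]_\omega=\ii\,d_\omega^{-3}\,e^{(\pi^2-2\pi\ii w)/2\omega}\,\{w\}_\omega,\\
\label{half}\{w+\tfrac\omega2\}_\omega=e^{-w^2/2\omega}\,\Theta_\omega(e^w),\qquad
d_\omega^3\,[w+\tfrac\omega2]_\omega=e^{-w^2/2\omega}\,\Theta_\omega(-e^w),\\
\label{triple}\Theta_\omega(z)=e^{\omega/24}\,d_\omega\prod_{\kappa\in\K,\;\kappa>0}(1+ze^{-\kappa\omega})(1+z^{-1}e^{-\kappa\omega}),\\
\label{sine}[w]_\omega=\frac\omega\pi\sin\frac{\pi w}\omega\,\prod_{m\ge1}
\frac{(1-p^me^{2\pi\ii w/\omega})(1-p^me^{-2\pi\ii w/\omega})}{(1-p^m)^2},\qquad p=e^{-4\pi^2/\omega}.
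\end{gather}
Finally, Kronecker's function is $\omega$-periodic in~$w$, and satisfies
\begin{equation}\label{Kron}
\Phi^\omega_\gamma(w)=\frac{[\gamma+w]_\omega}{[\gamma]_\omega\,[w]_\omega}
=\sum_{\kappa\in\gamma/\omega+\Z}\frac{e^{-\kappa w}}{1-e^{-\kappa\omega}},\qquad 0<\operatorname{Re}w<\omega.
\end{equation}

\subsection{The SOS partition function}
Fix a period $\ell>0$, a crossing parameter $\eta\in(0,\ell)$ and a dynamical parameter $\lambda\in\mathbb{R}$. Brackets without a subscript will refer to the period~$\ell$. Let $x_1,\ldots,x_n$ and $y_1,\ldots,y_n$ be spectral parameters, and write
\[\be=\ell-\eta,\qquad S_k=\{\lambda+k\eta\},\qquad u_{ij}=x_i-y_j,\qquad V=\sum_{i=1}^n(\eta-u_{ii}).\]
Give the block $\left(\begin{smallmatrix}h_{i-1,j-1}&h_{i-1,j}\\h_{i,j-1}&h_{ij}\end{smallmatrix}\right)$ of $h\in\HM(n)$ the following weight, with $u=u_{ij}$:
\begin{equation}\label{weights}
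\begin{gathered}
\begin{pmatrix}k&k\pm1\\k\pm1&k\pm2\end{pmatrix}\mapsto\frac{[\eta-u]}{[\eta]},\qquad
\begin{pmatrix}k&k\pm1\\k\mp1&k\end{pmatrix}\mapsto\frac{[u]}{[\eta]}\,\frac{\sqrt{S_{k+1}S_{k-1}}}{S_k},\\
\begin{pmatrix}k&k\pm1\\k\pm1&k\end{pmatrix}\mapsto\frac{\{\lambda+k\eta\pm u\}}{S_k}.
\end{gathered}
\end{equation}
These are Baxter's weights~\cite{Bax73}, in the real form used by Pearce and Seaton~\cite{PeaSea89}, and they are positive for $0<u<\eta$. The partition function $Z_n$ is the sum over $\HM(n)$ of the product of the weights of the $n^2$ blocks.

The weights satisfy the star--triangle relation~\cite{Bax73,PeaSea89}. By the usual argument (see Rosengren~\cite{Ros09}), it follows that $Z_n$ is symmetric in $x_1,\ldots,x_n$, and in $y_1,\ldots,y_n$.

\section{Previously-known and related results}\label{prev}
This section records the earlier results which are closest to those of Section~\ref{newres}.

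\subsection{The six-vertex model}
The product formula $|\HM(n)|=\prod_{i=0}^{n-1}(3i+1)!/(n+i)!$ of~\cite{Kup96,Zei96} gives
\begin{equation}\label{ASM}
\lim_{n\to\infty}|\HM(n)|^{1/n^2}=\tfrac{3\sqrt3}{4}.
\end{equation}
For general six-vertex weights, the closest analogue of Theorem~\ref{thm} is due to Bleher and Liechty~\cite{BleLie10}. They showed, by Riemann--Hilbert analysis, that the homogeneous antiferroelectric partition function has the form $C\,\vartheta_4(n\alpha)\,F^{n^2}(1+O(n^{-1}))$, with $\alpha$ and $F$ explicit.

\subsection{The elliptic Izergin--Korepin formula}
Expressions for $Z_n$ were obtained by Pakuliak, Rubtsov and Silantyev~\cite{PakRubSil08}, Rosengren~\cite{Ros09}, and Galleas~\cite{Gal13}, among others. The one needed here is a case of Rosengren's. Let $\phi=\Phi^\ell_{\ell/2}$, and define $D(z)$ and its coefficients $D_s$ by
\begin{equation}\label{D}
D(z)=\det_{1\le i,j\le n}\bigl(\phi(\eta-u_{ij})-z\,\phi(-u_{ij})\bigr)=\sum_{s=0}^nD_s\,z^s.
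\end{equation}
\begin{theorem*}[Rosengren]
The partition function is given by
\begin{equation}\label{IK}
Z_n=\frac{S_n}{\{\lambda+V+\frac\ell2\}}\;
\frac{\prod_{i,j=1}^n[u_{ij}]\,[\eta-u_{ij}]}{[\eta]^{n^2}\prod_{i<j}[x_i-x_j]\,[y_j-y_i]}\;
\sum_{s=0}^n\frac{\{\lambda+s\eta+\frac\ell2\}}{S_s}\,D_s.
\end{equation}
\end{theorem*}
Since the normalization differs from that of~\cite{Ros09}, a derivation is included in Section~\ref{IKsect}.

\subsection{The three-colour model}
For periodic boundary conditions, the free energy was computed by Baxter~\cite{Bax70}. For DWBC, the model was related to the SOS model by Razumov and Stroganov~\cite{RazStr09} and by Rosengren~\cite{Ros09}. Rosengren~\cite{Ros11} then expressed $\ZC_n$ in terms of a recursively defined sequence of polynomials, and conjectured that
\begin{equation}\label{conj}
\lim_{n\to\infty}\frac{\log\ZC_n(t_0,t_1,t_2)}{n^2}=\tfrac13\log(t_0t_1t_2)+\log W.
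\end{equation}
For $t_0=t_1=t_2$, this reduces to~\eqref{ASM}.

\section{Main results}\label{newres}
The theorem below is proved in Sections~\ref{compsect}--\ref{pf}, and Corollary~\ref{cor3C} is deduced from it in Section~\ref{pf3C}. The other corollaries are derived as they are stated.

\subsection{Main theorem}
Define
\begin{align}
\label{Pi}\Pi_n&=\prod_{i,j=1}^n\frac{[u_{ij}]_\ell\,[\eta-u_{ij}]_\ell}{[\eta]_\ell\,[u_{ij}]_\eta}\;
\prod_{1\le i<j\le n}\frac{[x_i-x_j]_\eta\,[y_i-y_j]_\eta}{[x_i-x_j]_\ell\,[y_i-y_j]_\ell},\\
\label{B}B(\lambda,V)&=\sum_{b\in\Z}\frac{1}{\{\lambda+b\eta\}_{\be}}\,
\exp\Bigl(-\frac{(\eta\lambda+b\eta\ell-\be V)^2}{2\ell\eta\be}\Bigr),
\end{align}
where $[0]_\eta/[0]_\ell$ is taken to be~$1$. For real $\lambda$ and $V$, the series~\eqref{B} lies between two positive constants which depend only on $\ell$ and~$\eta$.

\begin{theorem}\label{thm}
Let $0<\eta<\ell$ and $\varepsilon>0$. There is a constant $c>0$ such that, for all real $\lambda$ and all real spectral parameters with $\varepsilon\le u_{ij}\le\eta-\varepsilon$ for every $i$ and~$j$,
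\begin{equation}\label{main}
Z_n=\frac{d_{\be}^{\,2}}{d_\eta\,d_\ell^{\,2}}\;\{\lambda+n\eta\}\;B(\lambda,V)\;\Pi_n\,\bigl(1+O(e^{-cn})\bigr).
\end{equation}
The constant $c$ and the implied constant depend only on $\ell$, $\eta$ and $\varepsilon$, and can be chosen locally uniformly in $\ell$ and~$\eta$.
\end{theorem}

Thus, no power of $n$ occurs, and the dynamical parameter affects only a bounded factor.

\begin{corollary}\label{corfree}
If $u_{ij}=u\in(0,\eta)$ for all $i$ and $j$, then
\[\lim_{n\to\infty}Z_n^{1/n^2}=F(u)=\frac{[u]_\ell\,[\eta-u]_\ell}{[\eta]_\ell\,[u]_\eta}.\]
More generally, suppose that the hypothesis of Theorem~\ref{thm} holds for each~$n$, and that the empirical distributions of the $x_i$ and the $y_j$ converge weakly to $\nu_1$ and~$\nu_2$. Then $n^{-2}\log Z_n$ converges to
\[\iint\log F(x-y)\,d\nu_1(x)\,d\nu_2(y)
+\frac12\sum_{k=1}^2\iint\log\frac{[x-y]_\eta}{[x-y]_\ell}\,d\nu_k(x)\,d\nu_k(y).\]
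\end{corollary}
\begin{proof}
Take logarithms in~\eqref{main}. Since $|x_i-x_j|$ and $|y_i-y_j|$ are at most $\eta-2\varepsilon$, the integrands are bounded and continuous on the relevant ranges.
\end{proof}

\subsection{Corollaries for the three-colour model}
As $\ZC_n$ is homogeneous of degree $(n+1)^2$, it suffices to consider weights whose product is~$1$.

\begin{corollary}\label{cor3C}
Let $t_0,t_1,t_2$ be positive and not all equal, with $t_0t_1t_2=1$. Then there is a constant $c>0$ such that
\begin{equation}\label{3Casym}
\ZC_n(t_0,t_1,t_2)=C_n\,W^{n^2}\bigl(1+O(e^{-cn})\bigr),
\end{equation}
locally uniformly in the weights. Here $C_n$ is positive, depends only on $n$ modulo~$6$, and is given by
\begin{equation}\label{Cn}
C_n=\frac{2^{1/3}(1+\zeta)^{1/4}\,t^{\chi}}{(1-\zeta)^{7/12}(2+\zeta)^{1/3}(1+2\zeta)^{1/3}}\times
\begin{cases}(1+2\zeta)^{1/4}\,(1-\delta/t),&n\text{ even},\\
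(1+2/\zeta)^{1/4}\,(\delta/t-\zeta),&n\text{ odd},\end{cases}
\end{equation}
where $t=t_{-n}$, $\delta=\bigl(\zeta(1+\zeta)/2\bigr)^{1/3}$, and $\chi$ is $-1$ if $n\equiv1\pmod3$ and $1$ otherwise.
\end{corollary}

\begin{corollary}\label{corRos}
Rosengren's conjecture~\eqref{conj} holds for all positive $t_0$, $t_1$ and~$t_2$.
\end{corollary}
\begin{proof}
Use~\eqref{3Casym} and homogeneity if the weights are not all equal, and~\eqref{ASM} if they are.
\end{proof}

Let $N_k$ be the number of entries of $h\in\HM(n)$ which are congruent to $k$ modulo~$3$. Regard the RHS of~\eqref{conj} as a function $f(\theta)$ of $\theta=(\log t_0,\log t_1,\log t_2)$.

\begin{corollary}\label{corlim}
\textup{(i)} Let $h$ be chosen with probability proportional to its term in~\eqref{Z3C}, where the weights are not all equal, and let
\[\rho_k=\frac13+\frac{\zeta^2+4\zeta+1}{6(\zeta+2)(2\zeta+1)}\Bigl(1-\frac{3t_k^{-1}}{t_0^{-1}+t_1^{-1}+t_2^{-1}}\Bigr).\]
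Then the vector with entries $(N_k-\rho_kn^2-\frac23n)/n$ converges in distribution to a centred Gaussian vector whose covariance matrix is the Hessian of $f$ at~$\theta$.

\textup{(ii)} For a uniformly random ASM, $(N_0,N_1,N_2)/n^2$ satisfies a large deviation principle with speed $n^2$ and rate function $r\mapsto\sup_\theta\bigl(\theta\cdot r-f(\theta)+f(0)\bigr)$.
\end{corollary}
\begin{proof}
By~\eqref{sigma}, $d\log W/d\log T=(\sigma+4)/(6(2\sigma+5))$, which is continuous up to $\sigma=2$. Hence $f$ is differentiable everywhere, with gradient $(\rho_0,\rho_1,\rho_2)$, and it is smooth where $\zeta<1$. For~(i), apply~\eqref{3Casym} and homogeneity at $\theta$ and at $\theta+v/n$, for fixed $v\in\mathbb{R}^3$. Taylor's theorem then shows that the moment generating functions converge to the Gaussian one. Part~(ii) follows from Corollary~\ref{corRos} and the G\"artner--Ellis theorem~\cite[Thm.~2.3.6]{DemZei98}.
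\end{proof}

Note that~\eqref{3Casym} is not uniform as $\zeta\to1$, and that no central limit theorem is claimed for equal weights.

\section{Proofs}\label{proof}
Sections~\ref{DJsect} and~\ref{IKsect} give derivations of the two known determinant formulae which are needed. The new steps are in Sections~\ref{compsect}--\ref{pf3C}. Throughout,
\[\xi_s=s\eta-V.\]

\subsection{The Desnanot--Jacobi identity and the Frobenius determinant}\label{DJsect}
For an $n\times n$ matrix $M$, let $M_\mathrm{C}$ be obtained by removing rows $1$ and $n$ and columns $1$ and~$n$. For $i,j\in\{1,n\}$, let $M^{ij}$ be $M_\mathrm{C}$ bordered on the top by row~$i$ and on the left by column~$j$ of~$M$. The Desnanot--Jacobi identity~\cite[Sec.~3.5]{Bre99} is
\begin{equation}\label{DJ}
\det M\,\det M_\mathrm{C}=\det M^{11}\det M^{nn}-\det M^{1n}\det M^{n1}.
\end{equation}
For entries given by Kronecker's function, this recursion is solved by the formula of Frobenius~\cite{Fro82},
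\begin{equation}\label{Frob}
\det_{1\le i,j\le n}\bigl(\Phi^\omega_\gamma(a_i-b_j)\bigr)=
\frac{[\gamma+\sum_i(a_i-b_i)]_\omega}{[\gamma]_\omega}\;
\frac{\prod_{i<j}[a_i-a_j]_\omega\,[b_j-b_i]_\omega}{\prod_{i,j}[a_i-b_j]_\omega}.
\end{equation}
Indeed, the case $n=1$ is the definition, and the case $n=2$ is the three-term relation of Weierstrass. If~\eqref{Frob} holds for sizes $n-1$ and $n-2$, then, for generic parameters,
\[\frac{\det M^{ij}}{\det M_\mathrm{C}}=\Phi^\omega_{\gamma'}(a_i-b_j)\prod_{1<k<n}
\frac{[a_i-a_k]_\omega\,[b_k-b_j]_\omega}{[a_i-b_k]_\omega\,[a_k-b_j]_\omega},\qquad
\gamma'=\gamma+\sum_{1<k<n}(a_k-b_k).\]
Substituting this into~\eqref{DJ}, and using the case $n=2$ with $\gamma'$ in place of~$\gamma$, gives~\eqref{Frob} for size~$n$.

\subsection{Derivation of the elliptic Izergin--Korepin formula}\label{IKsect}\label{IKsect}
Proceed by induction on~$n$, both sides of~\eqref{IK} being~$1$ for $n=0$. Regard each side as a function of~$x_1$, with the other parameters generic and real. Let $E(x_1)=\{\lambda+u_{11}\}\prod_{j>1}[u_{1j}]$.

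If the $1$ in the first row of an ASM is in column~$r$, then the first row of blocks contributes a constant multiple of
\[\textstyle\prod_{j<r}[\eta-u_{1j}]\;\{\lambda+(r-1)\eta+u_{1r}\}\;\prod_{j>r}[u_{1j}].\]
Hence $Z_n$ is entire, and has the same multipliers as $E$ under $x_1\mapsto x_1+\ell$ and $x_1\mapsto x_1+2\pi\ii$. Comparing the numbers of theta factors and the sums of their arguments shows that the RHS of~\eqref{IK} also has these multipliers.

The RHS is entire as well. The poles of the entries of~\eqref{D} are cancelled by the prefactor, and $D(z)$ vanishes at $x_1=x_j$. It remains to consider $\lambda+V+\frac\ell2=\pi\ii$. Expanding~\eqref{D} by rows and using~\eqref{Frob},
\[D_s=(-1)^s\,\frac{[\frac\ell2-\xi_s]}{[\frac\ell2]}\sum_{|I|=s}C_I,\]
where $I$ is the set of rows in which $\phi(-u_{ij})$ is chosen, and $C_I$ is the corresponding last factor of~\eqref{Frob}. At the point under consideration, \eqref{shift} shows that $\{\lambda+s\eta+\frac\ell2\}/S_s$ equals $[\xi_s]/[\frac\ell2-\xi_s]$ times a factor independent of~$s$. The sum in~\eqref{IK} is therefore proportional to $\sum_I(-1)^{|I|}[\xi_{|I|}]\,C_I$. By~\eqref{Frob} again, this is minus the residue at $\gamma=0$ of
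\[\det\bigl(\Phi^\ell_\gamma(\eta-u_{ij})-\Phi^\ell_\gamma(-u_{ij})\bigr).\]
The entries of this determinant are regular at $\gamma=0$, so the sum vanishes.

Now set $u_{11}=\eta$. In a configuration of nonzero weight, $h_{11}=0$, and this fixes the first row and column of blocks. Since $\frac{S_1}{S_0}\prod_{j=2}^n\frac{S_jS_{j-2}}{S_{j-1}^2}=\frac{S_n}{S_{n-1}}$, it follows that
\[Z_n=\frac{S_n}{S_{n-1}}\prod_{j=2}^n\frac{[u_{1j}]\,[u_{j1}]}{[\eta]^2}\;Z_{n-1},\]
where $Z_{n-1}$ has parameters $x_2,\ldots,x_n$ and $y_2,\ldots,y_n$. The RHS of~\eqref{IK} satisfies the same relation, because only the pole of $\phi(\eta-u_{11})$ contributes.

By induction and symmetry, the difference of the two sides thus vanishes at $x_1=y_j+\eta$ for every~$j$. If it were not identically zero, its quotient by $E$ would be an elliptic function. Comparing the sums of zeros and poles would then give $\lambda+n\eta\equiv\pi\ii$ modulo $\ell\Z+2\pi\ii\Z$, which is impossible for real~$\lambda$. This proves~\eqref{IK}.

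\subsection{A comparison determinant}\label{compsect}
From here until the end of Section~\ref{pf}, the hypothesis of Theorem~\ref{thm} is assumed, and all constants depend only on $\ell$, $\eta$ and~$\varepsilon$. By symmetry and continuity, it can be assumed that $x_1>\dots>x_n$ and $y_1<\dots<y_n$. The variable $z$ is restricted to the unit circle.

Applying~\eqref{Kron} to $\phi(\eta-u)$ and to $\phi(-u)=\phi(\ell-u)$ gives, for $0<\operatorname{Re}u<\eta$,
\[\phi(\eta-u)-z\,\phi(-u)=\sum_{\kappa\in\K}m_z(\kappa)\,e^{\kappa u},\qquad
m_z(\kappa)=\frac{e^{-\kappa\eta}-ze^{-\kappa\ell}}{1-e^{-\kappa\ell}}.\]
These coefficients will be compared with those of
\[G_z(u)=\sum_{\kappa\in\K}\mt_z(\kappa)\,e^{\kappa u},\qquad\mt_z(\kappa)=\frac{z}{1+ze^{\kappa\eta}}.\]
Let $\Dt(z)=\det\bigl(G_z(u_{ij})\bigr)$. If $z=e^w$, then by~\eqref{Kron},
\[G_z(u)=e^{(w+\pi\ii)(\eta-u)/\eta}\,\Phi^\eta_{w+\eta/2+\pi\ii}(\eta-u).\]
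Hence \eqref{Frob}, \eqref{shift} and~\eqref{half} give
\begin{equation}\label{Dt}
\Dt(z)=e^{-V^2/2\eta}\,\frac{\Theta_\eta(ze^V)}{\Theta_\eta(z)}\;\mathcal{C},\qquad
\mathcal{C}=\frac{\prod_{i<j}[x_i-x_j]_\eta\,[y_j-y_i]_\eta}{\prod_{i,j}[u_{ij}]_\eta}.
\end{equation}
This remains valid for complex spectral parameters with $0<\operatorname{Re}u_{ij}<\eta$. In the real case, $\mathcal{C}>0$, and~\eqref{half} shows that $\Dt(1)/\mathcal{C}$ lies between two positive constants.

The ratio of the coefficients is
\[g_z(\kappa)=\frac{m_z(\kappa)}{\mt_z(\kappa)}=\frac{(1-ze^{-\kappa\be})(1+z^{-1}e^{-\kappa\eta})}{1-e^{-\kappa\ell}},\]
and it satisfies $g_z(-\kappa)=g_{1/z}(\kappa)$. Since $|z|=1$ and $|\kappa|\ge\frac12$, there is a constant $c_0>0$ such that
\begin{equation}\label{gbound}
g_z(\kappa)=1+O(e^{-c_0|\kappa|}),\qquad|\mt_z(\kappa)|=\mt_1(\kappa)\bigl(1+O(e^{-c_0|\kappa|})\bigr).
\end{equation}
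Also, by~\eqref{triple} and $\ell=\eta+\be$,
\begin{equation}\label{Gamma}
\Gamma(z)=\prod_{\kappa\in\K}g_z(\kappa)=\frac{d_\ell}{d_\eta\,d_{\be}}\;\frac{\Theta_{\be}(-z)\,\Theta_\eta(z)}{\Theta_\ell(-1)}.
\end{equation}

For a subset $K=\{\kappa_1>\dots>\kappa_n\}$ of $\K$, let $\Omega(K)=\det(e^{\kappa_ax_i})\det(e^{-\kappa_ay_j})$. Both factors are positive, since the kernel $e^{\kappa x}$ is strictly totally positive. The Cauchy--Binet formula gives the absolutely convergent expansions
\begin{equation}\label{CB}
D(z)=\sum_K\Omega(K)\prod_{\kappa\in K}m_z(\kappa),\qquad\Dt(z)=\sum_K\Omega(K)\prod_{\kappa\in K}\mt_z(\kappa).
\end{equation}
Let $\Prob$ be the probability measure which gives $K$ the mass $\Omega(K)\prod_{\kappa\in K}\mt_1(\kappa)/\Dt(1)$.

\subsection{One free row and one free column}
The next lemma says that, with overwhelming probability, $K$ contains every half-integer in an interval about~$0$ of length proportional to~$n$.

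\begin{lemma}\label{hole}
There is a constant $\varrho<1$ such that $\Prob(\kappa\notin K)=O(\varrho^{2n}e^{2\eta|\kappa|})$ for all $\kappa\in\K$.
\end{lemma}
\begin{proof}
Write $M=\bigl(G_1(u_{ij})\bigr)$ and $\mt=\mt_1$. Replacing $\mt(\kappa)$ by~$0$ removes from~\eqref{CB} exactly those $K$ which contain~$\kappa$, and it changes $M$ by a matrix of rank one. Therefore
\begin{equation}\label{rank1}
\Prob(\kappa\notin K)=1-\mt(\kappa)\sum_{i,j}e^{-\kappa y_j}(M^{-1})_{ji}\,e^{\kappa x_i}.
\end{equation}
Now border $M$ with a row and a column having parameters $x$ and $y$, and let $R(x,y)$ be the ratio of the new determinant to $\det M$. Then
\[R(x,y)=G_1(x-y)-\sum_{i,j}G_1(x-y_j)\,(M^{-1})_{ji}\,G_1(x_i-y).\]
Let $\alpha=(x_1+x_n)/2$ and $\beta=(y_1+y_n)/2$. On the lines $\operatorname{Re}x=\alpha$ and $\operatorname{Re}y=\beta$, each argument of $G_1$ here has real part in $[\varepsilon,\eta-\varepsilon]$, so the series for $G_1$ can be inserted. Extracting the coefficient of $e^{\kappa x}e^{-\kappa y}$, and comparing with~\eqref{rank1}, gives
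\begin{equation}\label{coef}
\mt(\kappa)\,\Prob(\kappa\notin K)=\frac1{4\pi^2}\int_{-\pi}^{\pi}\!\int_{-\pi}^{\pi}
R(\alpha+\ii\tau,\beta+\ii\tau')\,e^{-\kappa(\alpha-\beta+\ii\tau-\ii\tau')}\,d\tau\,d\tau'.
\end{equation}
On the other hand, \eqref{Dt} for sizes $n+1$ and~$n$, together with~\eqref{half}, gives
\begin{equation}\label{R}
R(x,y)=\frac{\{V-x+y+\frac\eta2\}_\eta}{\{V+\frac\eta2\}_\eta\,[x-y]_\eta}\;
\prod_{j=1}^n\frac{[x-x_j]_\eta}{[x-y_j]_\eta}\;\prod_{j=1}^n\frac{[y_j-y]_\eta}{[x_j-y]_\eta}.
\end{equation}
The first factor is bounded on the region of integration.

For real $a$ and $|\tau|\le\pi$, the product~\eqref{sine} shows that $|[a+\ii\tau]_\eta|$ depends on $a$ only through its distance from $\eta\Z$, and is a strictly increasing function of that distance. By compactness,
\[\varrho=\max\Bigl\{\frac{|[a+\ii\tau]_\eta|}{|[a'+\ii\tau]_\eta|}\;:\;0\le a\le a'-\varepsilon,\ \ a'\le\tfrac\eta2,\ \ |\tau|\le\pi\Bigr\}<1.\]
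With $r=(x_1-x_n)/2$, we have $|\alpha-x_j|\le r$, whereas $r+\varepsilon\le\alpha-y_j\le\eta-r-\varepsilon$. Hence each factor of the first product in~\eqref{R} has modulus at most~$\varrho$. The same argument, with $\beta$ and $(y_n-y_1)/2$, applies to the second product. The lemma now follows from~\eqref{coef}, since $0<\alpha-\beta<\eta$ and $\mt(\kappa)\ge\frac12e^{-\eta|\kappa|}$.
\end{proof}

\subsection{A summation identity}
The remaining ingredient converts the signed sum over $s$ into the positive series~\eqref{B}. Let $Q_s=e^{-\be\xi_s^2/2\eta\ell}$. For every real~$m$,
\begin{equation}\label{square}
Q_s\,e^{-(\xi_s-m\ell)^2/2\ell}=e^{-m^2\be/2}\,e^{-(\xi_s-m\eta)^2/2\eta}.
\end{equation}

\begin{lemma}\label{sumlem}
For real $\lambda$ and $V$,
\begin{equation}\label{sumid}
\sum_{s\in\Z}Q_s\,\frac{[\xi_s+\frac\ell2]}{[\frac\ell2]}\;
\frac{\{\lambda+s\eta+\frac\ell2\}}{\{\lambda+s\eta\}\,\{\lambda+V+\frac\ell2\}}=\frac{d_{\be}^{\,3}}{d_\ell^{\,3}}\;B(\lambda,V).
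\end{equation}
\end{lemma}
\begin{proof}
Suppose that a meromorphic function of~$\mu$ is $2\pi\ii$-antiperiodic, and tends to zero uniformly along a sequence of vertical lines receding to $\pm\infty$. Suppose also that its poles are simple and, modulo $2\pi\ii$, lie at real points $\mu_k$ with summable residues~$r_k$. Then, by Cauchy's theorem, the function equals $\sum_kr_k/\bigl(2\sinh\frac12(\mu-\mu_k)\bigr)$. For example,
\begin{equation}\label{pfrac}
\frac{e^{-w^2/2\be}}{[w]_{\be}}=\sum_{m\in\Z}\frac{(-1)^m\,e^{-m^2\be/2}}{2\sinh\frac12(w-m\be)}.
\end{equation}

By continuity, $V$ can be taken to be generic. Apply the same expansion to
\[f_s(\mu)=e^{-\mu^2/2\ell}\,Q_s\,\frac{[\xi_s+\frac\ell2]\,[\mu+\xi_s+\frac\ell2]}{[\frac\ell2]\,[\mu+\xi_s]\,[\mu+\frac\ell2]}.\]
For each $m\in\Z$, there is a pole at $\mu=m\ell-\xi_s$, and by~\eqref{square} its residue is
\[(-1)^m\,e^{-m^2\be/2}\,e^{-\xi_{s-m}^2/2\eta}.\]
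The other poles are at $\mu=m\ell-\frac\ell2$, and their residues are $Q_s[\xi_s]$ times factors independent of~$s$. They disappear on summing over~$s$, since~\eqref{square} gives
\[d_\ell^3\sum_{s\in\Z}Q_s\,[\xi_s]=\sum_{m\in\K}(-1)^{m-1/2}e^{-m^2\be/2}\sum_{s\in\Z}e^{-(\xi_s-m\eta)^2/2\eta}=0.\]
Here the inner sum is independent of $m\in\K$, and the outer summand is odd in~$m$. Now put $b=s-m$, so that $\mu+\xi_s-m\ell=\mu+\xi_b-m\be$, and use~\eqref{pfrac}. For $\operatorname{Im}\mu=\pi$, all the sums converge absolutely, and
\[\sum_{s\in\Z}f_s(\mu)=\sum_{b\in\Z}\frac{e^{-\xi_b^2/2\eta}\,e^{-(\mu+\xi_b)^2/2\be}}{[\mu+\xi_b]_{\be}}.\]
Set $\mu=\lambda+V+\pi\ii$ and apply~\eqref{shift}. The LHS becomes $-\ii\,d_\ell^3\,e^{-(\lambda+V)^2/2\ell}$ times the LHS of~\eqref{sumid}, and the RHS becomes
\[-\ii\,d_{\be}^{\,3}\sum_{b\in\Z}\frac{e^{-\xi_b^2/2\eta}\,e^{-(\lambda+b\eta)^2/2\be}}{\{\lambda+b\eta\}_{\be}}.\]
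The proof is completed by noting that
\[\frac{\xi_b^2}{\eta}+\frac{(\lambda+b\eta)^2}{\be}-\frac{(\lambda+V)^2}{\ell}=\frac{(\eta\lambda+b\eta\ell-\be V)^2}{\ell\eta\be}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm}}\label{pf}
By~\eqref{gbound}, uniformly in $K$ and in $|z|=1$,
\[\prod_{\kappa\in K}|\mt_z(\kappa)|=O\Bigl(\prod_{\kappa\in K}\mt_1(\kappa)\Bigr),\qquad
\prod_{\kappa\in K}g_z(\kappa)-\Gamma(z)=O\Bigl(\sum_{\kappa\notin K}e^{-c_0|\kappa|}\Bigr).\]
Inserting these estimates into~\eqref{CB} gives
\[D(z)-\Gamma(z)\,\Dt(z)=O\Bigl(\Dt(1)\sum_{\kappa\in\K}e^{-c_0|\kappa|}\,\Prob(\kappa\notin K)\Bigr).\]
Use Lemma~\ref{hole} for $|\kappa|\le n\log(1/\varrho)/2\eta$, and bound the remaining probabilities by~$1$. This shows that the last sum is $O(e^{-c_1n})$ for some $c_1>0$. Hence, by~\eqref{Dt} and~\eqref{Gamma},
\begin{equation}\label{Dasym}
\frac{D(z)}{\mathcal{C}}=\frac{d_\ell}{d_\eta\,d_{\be}}\;\frac{e^{-V^2/2\eta}\,\Theta_{\be}(-z)\,\Theta_\eta(ze^V)}{\Theta_\ell(-1)}+O(e^{-c_1n}).
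\end{equation}
By~\eqref{square} and~\eqref{half}, the coefficient of $z^s$ in $e^{-V^2/2\eta}\,\Theta_{\be}(-z)\,\Theta_\eta(ze^V)$ is
\[\sum_{m\in\Z}(-1)^m\,e^{-m^2\be/2}\,e^{-(\xi_s-m\eta)^2/2\eta}=d_\ell^3\,Q_s\,[\xi_s+\tfrac\ell2],\]
while $\Theta_\ell(-1)=d_\ell^3\,[\frac\ell2]$. Integrating~\eqref{Dasym} against $z^{-s}$ over the unit circle therefore gives
\begin{equation}\label{Ds}
\frac{D_s}{\mathcal{C}}=\frac{d_\ell}{d_\eta\,d_{\be}}\;Q_s\,\frac{[\xi_s+\frac\ell2]}{[\frac\ell2]}+O(e^{-c_1n}),
\end{equation}
uniformly in~$s$.

Now substitute~\eqref{Ds} into~\eqref{IK}. The product of $\mathcal{C}$ and the middle factor of~\eqref{IK} is~$\Pi_n$. The function $\{\cdot\}$ is bounded above and away from zero on the real line, so the errors in~\eqref{Ds} contribute $O(ne^{-c_1n})\,\Pi_n$ in total. Moreover, $\varepsilon n\le V\le(\eta-\varepsilon)n$, so $|\xi_s|\ge\varepsilon n$ for $s<0$ and for $s>n$. The sum of the main terms can thus be extended to all $s\in\Z$ with an exponentially small error. Lemma~\ref{sumlem} then gives, for some $c>0$,
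\[\frac{Z_n}{\Pi_n}=\frac{d_{\be}^{\,2}}{d_\eta\,d_\ell^{\,2}}\;S_n\,B(\lambda,V)+O(e^{-cn}).\]
Since $S_n\,B(\lambda,V)$ is bounded away from zero, this is~\eqref{main}. Every bound used is locally uniform in $\ell$ and $\eta$, which completes the proof.

\subsection{Proof of Corollary~\ref{cor3C}}\label{pf3C}
Take $\eta=2\ell/3$ and $u_{ij}=\ell/3$ for all $i$ and~$j$, so that $\be=\ell/3$ and $V=n\ell/3$. Then $S_k$ has period~$3$ in~$k$. Define
\begin{equation}\label{tk}
t_k=S_0S_1S_2/S_k^3,\qquad q=e^{-\ell/3},\qquad e_j=d_{j\ell/3}.
\end{equation}

\subsubsection*{The partition functions}
We have $[u]=[\eta-u]=[\eta]$ and $\{\lambda+k\eta\pm u\}=S_{k\mp1}$. Checking the three cases of~\eqref{weights} shows that a block $\left(\begin{smallmatrix}a&b\\b'&a'\end{smallmatrix}\right)$ has weight $(t_at_{a'})^{1/3}(t_bt_{b'})^{1/6}$. In the product over blocks, an interior entry therefore has exponent~$1$, and a boundary entry other than a corner has exponent~$\frac12$. The corners together contribute $t_0^{2/3}t_n^{1/3}$. Consequently,
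\begin{equation}\label{SOS3C}
\ZC_n(t_0,t_1,t_2)=t_0^{4/3}\,t_n^{5/3}\prod_{j=1}^{n-1}t_j^2\;Z_n.
\end{equation}

\subsubsection*{Modular parameters}
The following parameterization is due to Alaca, Alaca and Williams~\cite{AlaAlaWil06} (see also Williams~\cite{Wil12}). Let $\varphi(q)=\sum_{m\in\Z}q^{m^2}$, and put
\[\zeta=\frac{\varphi(q)^2-\varphi(q^3)^2}{2\varphi(q^3)^2},\qquad\varkappa=\frac{\varphi(q^3)^3}{\varphi(q)}.\]
As $q$ runs from $0$ to $1$, so does~$\zeta$. Then
\[a(q)=\sum_{i,j\in\Z}q^{i^2+ij+j^2}=(1+4\zeta+\zeta^2)\,\varkappa,\]
and each $e_j^{24}/\varkappa^{12}$ is a product of powers, with the following exponents:
\begin{equation}\label{table}
\begin{array}{c|rrrrrr}
j&2&\zeta&1-\zeta&1+\zeta&1+2\zeta&2+\zeta\\\hline
1&-4&1&12&4&3&3\\
2&-8&2&6&2&6&6\\
3&-4&3&4&12&1&1\\
4&-16&4&3&1&3&12\\
6&-8&6&2&6&2&2\\
12&-16&12&1&3&1&4
\end{array}
\end{equation}

The triple product identity~\eqref{triple} gives
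\begin{equation}\label{prodS}
S_0S_1S_2=\frac{e_3^3}{e_1}\,\{\lambda\}_{\ell/3}.
\end{equation}
Next, expand $S_k^3$ as a sum over $(m_1,m_2,m_3)\in\K^3$, and put $i=m_1-m_2$, $j=m_2-m_3$ and $\bar m=(m_1+m_2+m_3)/3$. The general term is
\[q^{i^2+ij+j^2}\,e^{-3(\lambda+k\eta-\bar m\ell)^2/2\ell}.\]
For fixed $i$ and~$j$, the number $\bar m-2k/3$ runs once through $\frac13\K$ as $\bar m$ and $k\in\{0,1,2\}$ vary. Hence $S_0^3+S_1^3+S_2^3=a(q)\,\{\lambda\}_{\ell/3}$, and so
\[T^{1/3}=t_0^{-1}+t_1^{-1}+t_2^{-1}=\frac{a(q)\,e_1}{e_3^3}=\frac{2^{1/3}(1+4\zeta+\zeta^2)}{\zeta^{1/3}(1+\zeta)^{4/3}}.\]
The present $\zeta$ is therefore that of~\eqref{TW}.

Every triple allowed in Corollary~\ref{cor3C} has the form~\eqref{tk}. To see this, choose $\ell$ so as to obtain the required value of~$\zeta$. In logarithmic coordinates, the triples with product~$1$ and this value of $\zeta$ form a closed convex plane curve, on which cyclic permutation acts as a rotation through $2\pi/3$. As $\lambda$ varies, \eqref{tk} traces a connected subset of this curve. The subset is invariant under the rotation, which is induced by $\lambda\mapsto\lambda+\eta$, and so it is the whole curve. Also, $\ell$ stays in a compact subset of $(0,\infty)$ when the triple stays in a compact set avoiding $(1,1,1)$.

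\subsubsection*{The growth rate}
Euler's pentagonal number theorem gives $[\ell/3]_\ell=e_1/e_3^3$, and~\eqref{half} and~\eqref{triple} give $[\ell/3]_{2\ell/3}=e_1^2/e_2^4$. By~\eqref{Pi} and~\eqref{table},
\[\Pi_n=\Bigl(\frac{e_2^4}{e_1\,e_3^3}\Bigr)^{n^2}=W^{n^2}.\]

\subsubsection*{The constant}
Let $\Lambda(w)=\sum_{b\in\Z}e^{-(w-b\ell)^2/\ell}$ and $w_n=\lambda-n\eta$. In~\eqref{B}, the denominators are now all equal to $\{\lambda\}_{\ell/3}$, and the exponentials sum to $\Lambda(w_n+\frac{n\ell}2)$. Theorem~\ref{thm} and~\eqref{prodS} give
\begin{equation}\label{Z3asym}
Z_n=\frac{e_1e_3}{e_2}\;\frac{S_n\,\Lambda(w_n+\frac{n\ell}2)}{S_0S_1S_2}\;W^{n^2}\bigl(1+O(e^{-cn})\bigr),
\end{equation}
in which the coefficient of $W^{n^2}$ is positive.

To express this in terms of the weights, multiply two Gaussian series to obtain
\begin{equation}\label{add}
\{w+v\}\{w-v\}=\Lambda(v)\,\Lambda(w+\tfrac\ell2)+\Lambda(v+\tfrac\ell2)\,\Lambda(w).
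\end{equation}
By~\eqref{triple}, the coefficients for $v=0$ and $v=\ell/3$ are
\begin{alignat*}{2}
a_0&=\Lambda(0)=\frac{e_6^5}{e_3^2\,e_{12}^2},&\qquad a_1&=\Lambda(\tfrac\ell2)=\frac{2e_{12}^2}{e_6},\\
b_0&=\Lambda(\tfrac\ell3)=\frac{e_2^2\,e_3\,e_{12}}{e_1\,e_4\,e_6},&\qquad b_1&=\Lambda(\tfrac{5\ell}6)=\frac{e_4\,e_6^2}{e_2\,e_{12}}.
\end{alignat*}
Squaring $e_1=\sum_{m\in\Z}(-1)^me^{-\ell(m+1/6)^2/2}$ in the same way gives $a_0b_1-a_1b_0=e_1^2$.

Put $t=t_{-n}$ and $P=(S_0S_1S_2)^{1/3}$. At $w=w_n$, the LHS of~\eqref{add} equals $P^2t^{-2/3}$ for $v=0$, and $P^2t^{1/3}$ for $v=\ell/3$. Solving these two equations,
\[\Lambda(w_n)=\frac{P^2t^{1/3}}{e_1^2}\,(a_0-b_0/t),\qquad
\Lambda(w_n+\tfrac\ell2)=\frac{P^2t^{1/3}}{e_1^2}\,(b_1/t-a_1).\]
Furthermore, $S_n=Pt_n^{-1/3}$, and checking the three residues of $n$ shows that
\[(t_0t_n)^{4/3}\,t^{1/3}\prod_{j=1}^{n-1}t_j^2=t^\chi.\]
Thus, \eqref{SOS3C} and~\eqref{Z3asym} give~\eqref{3Casym}, with
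\[C_n=\frac{e_3\,t^\chi}{e_1e_2}\times\begin{cases}a_0-b_0/t,&n\text{ even},\\b_1/t-a_1,&n\text{ odd}.\end{cases}\]
Finally, \eqref{table} gives $b_0/a_0=\delta$ and $b_1/a_1=\delta/\zeta$, together with
\begin{align*}
\frac{e_3\,a_0}{e_1e_2}&=\frac{2^{1/3}(1+\zeta)^{1/4}}{(1-\zeta)^{7/12}(1+2\zeta)^{1/12}(2+\zeta)^{1/3}},\\
\frac{e_3\,a_1}{e_1e_2}&=\frac{2^{1/3}\zeta^{3/4}(1+\zeta)^{1/4}}{(1-\zeta)^{7/12}(1+2\zeta)^{1/3}(2+\zeta)^{1/12}}.
\end{align*}
Substituting these expressions yields~\eqref{Cn}.

\begin{thebibliography}{99}
\bibitem{AlaAlaWil06} A.~Alaca, \c{S}.~Alaca and K.~S.~Williams, \emph{On the two-dimensional theta functions of the Borweins}, Acta Arith. \textbf{124} (2006), 177--195.
\bibitem{Bax70} R.~J.~Baxter, \emph{Three-colorings of the square lattice: a hard squares model}, J. Math. Phys. \textbf{11} (1970), 3116--3124.
\bibitem{Bax73} R.~J.~Baxter, \emph{Eight-vertex model in lattice statistics and one-dimensional anisotropic Heisenberg chain.~II}, Ann. Physics \textbf{76} (1973), 25--47.
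\bibitem{Beh13} R.~E.~Behrend, \emph{Multiply-refined enumeration of alternating sign matrices}, Adv. Math. \textbf{245} (2013), 439--499.
\bibitem{BleFok06} P.~Bleher and V.~Fokin, \emph{Exact solution of the six-vertex model with domain wall boundary conditions. Disordered phase}, Comm. Math. Phys. \textbf{268} (2006), 223--284.
\bibitem{BleLie10} P.~Bleher and K.~Liechty, \emph{Exact solution of the six-vertex model with domain wall boundary conditions: antiferroelectric phase}, Comm. Pure Appl. Math. \textbf{63} (2010), 779--829.
\bibitem{Bor07} A.~Borodin, \emph{Periodic Schur process and cylindric partitions}, Duke Math. J. \textbf{140} (2007), 391--468.
\bibitem{Bre99} D.~M.~Bressoud, \emph{Proofs and confirmations}, Cambridge University Press, 1999.
\bibitem{Buf26} A.~Bufetov, \emph{Limit shape for domain-wall six-vertex model}, arXiv:2609.20576.
\bibitem{DemZei98} A.~Dembo and O.~Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.
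\bibitem{Fro82} G.~Frobenius, \emph{\"Uber die elliptischen Functionen zweiter Art}, J. Reine Angew. Math. \textbf{93} (1882), 53--68.
\bibitem{Gal13} W.~Galleas, \emph{Refined functional relations for the elliptic SOS model}, Nuclear Phys. B \textbf{867} (2013), 855--871.
\bibitem{GorLie23} V.~Gorin and K.~Liechty, \emph{Boundary statistics for the six-vertex model with DWBC}, arXiv:2310.12735.
\bibitem{Ize87} A.~G.~Izergin, \emph{Partition function of the six-vertex model in a finite volume}, Soviet Phys. Dokl. \textbf{32} (1987), 878--879.
\bibitem{KitMaiSlaTer02} N.~Kitanine, J.~M.~Maillet, N.~A.~Slavnov and V.~Terras, \emph{Large distance asymptotic behaviour of the emptiness formation probability of the XXZ spin-$\frac12$ Heisenberg chain}, J. Phys. A \textbf{35} (2002), L753--L758.
\bibitem{Kor82} V.~E.~Korepin, \emph{Calculation of norms of Bethe wave functions}, Comm. Math. Phys. \textbf{86} (1982), 391--418.
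\bibitem{KorZin00} V.~Korepin and P.~Zinn-Justin, \emph{Thermodynamic limit of the six-vertex model with domain wall boundary conditions}, J. Phys. A \textbf{33} (2000), 7053--7066.
\bibitem{Kup96} G.~Kuperberg, \emph{Another proof of the alternating-sign matrix conjecture}, Internat. Math. Res. Notices (1996), 139--150.
\bibitem{PakRubSil08} S.~Pakuliak, V.~Rubtsov and A.~Silantyev, \emph{The SOS model partition function and the elliptic weight functions}, J. Phys. A \textbf{41} (2008), 295204.
\bibitem{PeaSea89} P.~A.~Pearce and K.~A.~Seaton, \emph{Exact solution of cyclic solid-on-solid lattice models}, Ann. Physics \textbf{193} (1989), 326--366.
\bibitem{RazStr09} A.~V.~Razumov and Yu.~G.~Stroganov, \emph{Three-coloring statistical model with domain wall boundary conditions: functional equations}, Theoret. Math. Phys. \textbf{161} (2009), 1325--1339.
\bibitem{Ros09} H.~Rosengren, \emph{An Izergin--Korepin-type identity for the 8VSOS model, with applications to alternating sign matrices}, Adv. in Appl. Math. \textbf{43} (2009), 137--155.
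\bibitem{Ros11} H.~Rosengren, \emph{The three-colour model with domain wall boundary conditions}, Adv. in Appl. Math. \textbf{46} (2011), 481--535.
\bibitem{Wei76} A.~Weil, \emph{Elliptic functions according to Eisenstein and Kronecker}, Springer, 1976.
\bibitem{WhiWat27} E.~T.~Whittaker and G.~N.~Watson, \emph{A course of modern analysis}, 4th ed., Cambridge University Press, 1927.
\bibitem{Wil12} K.~S.~Williams, \emph{Fourier series of a class of eta quotients}, Int. J. Number Theory \textbf{8} (2012), 993--1004.
\bibitem{Zei96} D.~Zeilberger, \emph{Proof of the alternating sign matrix conjecture}, Electron. J. Combin. \textbf{3} (1996), no.~2, R13.
\bibitem{Zin00} P.~Zinn-Justin, \emph{Six-vertex model with domain wall boundary conditions and one-matrix model}, Phys. Rev. E \textbf{62} (2000), 3411--3418.
\end{thebibliography}
\end{document}
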